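\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\D{\mathcal{D}}
\def\U{\mathcal{U}}
\def\osc{\operatorname*{osc}}
\def\dv{\operatorname{div}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]

\begin{document}

\title{Restoration of isotropy and homogenization on Sierpinski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an anisotropic conductor cut in the shape of a pre-Sierpinski carpet is isotropic at large scales: the ratio of its effective resistances in two coordinate directions tends to $1$ with the number of scales. Barlow, Hattori, Hattori and Watanabe conjectured this for the standard planar carpet. We obtain it for every generalized carpet in every dimension, and for every uniformly elliptic stationary random conductivity with finite range of dependence whose law is invariant under coordinate reflections. The corresponding diffusion converges to the Brownian motion on the carpet. The proof starts from a two-scale estimate at a fixed scale ratio, which shows that currents unable to turn become exponentially inefficient.
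\end{abstract}

\tableofcontents

\section{Introduction}
Homogenization in Euclidean space preserves anisotropy. The effective conductivity is a matrix, and a constant matrix is its own effective conductivity. Barlow, Hattori, Hattori and Watanabe \cite{BHHW95,BHHW97} predicted that this changes when the conductor has holes at every scale. They cut the $n$-th stage of the planar Sierpinski carpet out of a material with different horizontal and vertical conductivities, and conjectured that the ratio of the horizontal and vertical resistances tends to $1$ as $n\to\infty$. They proved a weak form of this \emph{restoration of isotropy}: for large $n$ the ratio lies between two constants which do not depend on the material.

On finitely ramified fractals such questions reduce to the iteration of a finite-dimensional map, and homogenization theorems are available (Kumagai and Kusuoka \cite{KK96}, Kumagai \cite{Ku04}). Carpets admit no such reduction. Barlow and Bass \cite{BB00} proved Harnack inequalities and heat kernel bounds for all uniformly elliptic conductivities on pre-carpets. These give subsequential scaling limits but do not identify them. Barlow, Bass, Kumagai and Teplyaev \cite{BBKT} proved that, up to a time constant, only one diffusion on the carpet is invariant under all local isometries. Cao and Chen \cite{CC24} then showed that the renormalized resistances converge for the constant isotropic conductivity. The last two results use invariance under permutations of the coordinates, which is exactly what an anisotropic medium lacks. As far as we know the conjecture has remained open, and no scaling limit has been identified for a random conductivity on a carpet.

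We prove the conjecture for all generalized Sierpinski carpets in all dimensions $d\ge2$. The conductivity may be periodic or random, and we show that the diffusion itself converges to the Brownian motion on the carpet. The medium survives in the limit only through a scalar normalization of time.

The starting point is an idea of Ben Arous and Owhadi \cite{BO03}. They showed, for superpositions of periodic potentials, that no asymptotic separation of scales is needed to make an effective diffusivity decay exponentially in the number of scales. It is enough to have a variational two-scale inequality, with a definite gain at a bounded ratio, in a form that can be iterated. They used this ``perpetual homogenization'' to explain slow diffusion. We use it to eliminate anisotropy. Compared with unconstrained currents, currents forced to run straight lose a fixed factor of conductance every two scales. A limiting conductor must therefore conduct in at least two directions. Applying this fact to an auxiliary energy, which measures increments along one coordinate direction only, leads to a uniqueness theorem that does not assume permutation invariance.

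Several other ingredients are borrowed. The construction of a corner flow by reflection comes from \cite{BB90}. Folding, and the deduction of uniqueness from a uniform comparison by subtracting two forms, come from \cite{BBKT}. Limits of discrete energies on carpets go back to Kusuoka and Zhou \cite{KZ92}, and the treatment of random $\Gamma$-limits follows Dal Maso and Modica \cite{DMM86}.

Section \ref{secmodel} defines the medium. The results are stated in Section \ref{secres} and proved in Section \ref{secproofs}.

\section{The carpet and the medium}\label{secmodel}
Fix integers $d\ge2$ and $\ell\ge3$, and a proper subset $S$ of $\{0,\dots,\ell-1\}^d$ with $m$ elements. Let $Q=[0,1]^d$ and $\Psi_s(x)=(x+s)/\ell$. For a word $w\in S^n$ put $\Psi_w=\Psi_{w_1}\circ\dots\circ\Psi_{w_n}$, and set
\[
Q_w=\Psi_w(Q),\qquad F_n=\bigcup_{w\in S^n}Q_w,\qquad F=\bigcap_nF_n,\qquad F_w=\Psi_w(F).
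\]
The set $F$ is the carpet, and the $F_w$ with $w\in S^n$ are its cells of level $n$. We write $f_w=f\circ\Psi_w$. The pre-carpet $P_n=\ell^nF_n$ is a union of $m^n$ unit cubes, and $P=\bigcup_nP_n$. The reflection $x_j\mapsto1-x_j$ is denoted by $\sigma_j$.

\begin{enumerate}
\item \underline{Hypotheses on the pattern $S$}\\
We assume that $F$ is a generalized Sierpinski carpet in the sense of \cite{BBKT}:
\begin{itemize}
\item[(H1)] $F_1$ is invariant under all isometries of $Q$.
\item[(H2)] The interior of $F_1$ is connected.
\item[(H3)] If $n\ge1$ and $B$ is a cube made of $2^d$ grid cubes of side $\ell^{-n}$, the interior of $F_1\cap B$ is empty or connected.
\item[(H4)] $F_1$ contains the segment $[0,1]\times\{0\}^{d-1}$.
\end{itemize}
By (H1) and (H4), $F$ contains all the edges of all the cubes $Q_w$. An edge parallel to the $j$-th axis is called a $j$-edge.

\item \underline{Hypotheses on the conductivity $a$}\\
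Fix $\Lambda\ge1$. A \emph{medium} is a measurable field $a$ of symmetric matrices on $\R^d$ with $\Lambda^{-1}I\le a\le\Lambda I$. We consider a random medium such that:
\begin{itemize}
\item[(A1)] Its law is invariant under translations by $\Z^d$.
\item[(A2)] Its restrictions to two sets are independent whenever the distance between the sets exceeds a fixed constant.
\item[(A3)] For each $j$, the field $x\mapsto\sigma_j'\,a(\sigma_jx)\,\sigma_j'$ has the same law as $a$, where $\sigma_j'$ is the linear part of $\sigma_j$.
\end{itemize}
\end{enumerate}
Examples are constant diagonal matrices, periodic media with reflection symmetry, and media equal to independent copies of one random diagonal matrix on the unit cubes. No relation between the different directions is assumed.

The effective resistance $R^n_j$ in direction $j$ is given by
\[
\frac1{R^n_j}=\inf\Big\{\int_{P_n}\nabla u\cdot a\nabla u\,dx:\ u=0\text{ on }\{x_j=0\},\ u=1\text{ on }\{x_j=\ell^n\}\Big\}.
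\]

Let $\mu$ be the self-similar probability measure on $F$, so that $\mu(F_w)=m^{-n}$ for $w\in S^n$. The Brownian motion $B$ on $F$ is the diffusion associated with a strongly local regular Dirichlet form $(\E,\F)$ on $L^2(F,\mu)$ which has the following properties \cite{BB99,BBKT,Hi13}; see also the summary in \cite{Ka23}. It is invariant under the isometries of $Q$. With $\F_c=\F\cap C(F)$, a continuous function $f$ belongs to $\F_c$ if and only if all the $f_s$ do, and
\begin{equation}\label{selfsim}
\E(f)=\rho\sum_{s\in S}\E(f_s).
\end{equation}
The constant $\rho>0$ is the resistance factor of the carpet. The fractal and walk dimensions are defined by $m=\ell^{d_f}$ and $\rho m=\ell^{d_w}$, and $d_w\ge2$.

Let $\Theta_j$ be the set of $\theta\in\F_c$ with $0\le\theta\le1$, $\theta=0$ on $\{x_j=0\}$ and $\theta=1$ on $\{x_j=1\}$. The conductance in direction $j$ of a nonnegative quadratic form $D$ on $\F_c$ is
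\[
\kappa_j(D)=\inf_{\theta\in\Theta_j}D(\theta).
\]
The number $\kappa_j(\E)$ is positive and does not depend on $j$. We normalize $\E$ so that it equals $1$.

\section{Main results}\label{secres}
\subsection{Rigidity of the effective energy}
\subsubsection{The cost of straight currents}
A \emph{column} of level $n$ in direction $j$ is a row of $\ell^n$ grid cubes of side $\ell^{-n}$ joining the faces $\{x_j=0\}$ and $\{x_j=1\}$ of $Q$. It is \emph{full} if it is contained in $F_n$. Let $N\ge1$ be the number of full columns of level $1$ in a given direction. A column of level $n$ is full exactly when each of its $n$ transverse digits is that of a full column of level $1$. There are thus $N^n$ full columns of level $n$.

\begin{Theorem}\label{thmcut}
For every generalized Sierpinski carpet, $\rho N<\ell$.
\end{Theorem}

\begin{Remark}
For $a=I$, the full columns of $P_n$ have total conductance $(N/\ell)^n$, while $P_n$ has conductance of order $\rho^{-n}$. The inequality $\rho N\le\ell$ is therefore Rayleigh's cutting bound. Its strictness says that straight currents are exponentially worse than optimal ones. A strict bound for $\rho$ from the other side, namely $d_w>2$, is proved in \cite{Ka23}.
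\end{Remark}

\subsubsection{Uniqueness without permutation symmetry}
The next definition records what a scaling limit of the energies inherits from (A1)--(A3). It is built from identical tiles at every level, and each tile has reflection symmetry.

\begin{Definition}
A \emph{tiled form} is a sequence $D=(D_n)_{n\ge0}$ of quadratic forms on $\F_c$ such that, for some constant $C$ and all $n$, $j$ and $f$,
\[
0\le D_n\le C\E,\qquad D_n(f\circ\sigma_j)=D_n(f),\qquad D_n(f)=\rho\sum_{s\in S}D_{n+1}(f_s).
\]
The least such $C$ is denoted by $\|D\|$. We identify $\E$ with the constant sequence.
\end{Definition}

The forms $D_n$ may a priori be degenerate, and they are not assumed to be closable or Markovian. Theorem \ref{thmcut} prevents them from conducting in a single direction.

\begin{Corollary}\label{corturn}
For every $\eta>0$ there is $C_\eta$, depending only on $\eta$ and the carpet, such that for every tiled form $D$ and all $n$ and $i$,
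\[
\kappa_i(D_n)\le\eta\|D\|+C_\eta\max_{j\ne i}\kappa_j(D_n).
\]
\end{Corollary}

From this we deduce a complete classification.

\begin{Theorem}\label{thmuniq}
For every tiled form $D$ there is $\lambda\ge0$ such that $D_n=\lambda\E$ for all $n$.
\end{Theorem}

\begin{Remark}
On the full cube, the forms $\sum_ja_j\int|\partial_jf|^2$ are counterexamples. There $\rho N=\ell$, and Theorem \ref{thmcut} is the only step of the proof that fails.
\end{Remark}

\subsection{Isotropic behavior at large scales}
Assume (A1)--(A3), and let $r_n=\EE[R_1^n]$.

\begin{Theorem}\label{thmres}
There are constants $c,C>0$, depending only on the carpet and $\Lambda$, such that $c\rho^n\le r_n\le C\rho^n$. For every $j\in\{1,\dots,d\}$,
\[
R^n_j/r_n\longrightarrow1\quad\text{in probability as }n\to\infty.
\]
\end{Theorem}

\begin{Corollary}[Restoration of isotropy]\label{coriso}
If $a$ is a constant positive diagonal matrix, then $R^n_i/R^n_j\to1$ for all $i$ and $j$.
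\end{Corollary}

The conjecture of \cite{BHHW95,BHHW97} is the case $d=2$, $\ell=3$, $m=8$ of this corollary.

Let $Y^n$ be the diffusion in $P_n$ with generator $\dv(a\nabla)$ and conormal reflection on the boundary. Put
\[
X^n_t=\ell^{-n}\,Y^n(m^nr_nt).
\]
The time factor $m^nr_n$ is of order $\ell^{nd_w}$. We write $E^a_x$ for the expectation in the fixed medium $a$ when $X^n_0=x$.

\begin{Theorem}\label{thmdiff}
For every $T>0$ and every bounded continuous function $\Phi$ on $C([0,T];Q)$,
\[
\sup_{x\in F}\big|E^a_x[\Phi(X^n)]-E_x[\Phi(B)]\big|\longrightarrow0\quad\text{in probability}.
\]
\end{Theorem}

\begin{Remark}
Hypothesis (A3) is used in an essential way, so constant matrices with nonzero off-diagonal entries are not covered. We obtain no rate of convergence, and for random media we do not claim almost sure convergence.
\end{Remark}

\section{Proofs}\label{secproofs}
The letters $c$ and $C$ denote positive constants which depend only on the carpet and, where a medium is involved, on $\Lambda$. Other dependences are shown by subscripts.

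\subsection{Preliminaries}
\subsubsection{Known estimates}
Besides the description of $\E$ in Section \ref{secmodel}, we use the following facts. In them $\beta>0$ is a small constant.

\begin{itemize}
\item[(E1)] \cite{BB99,BBKT} The semigroup $T_t$ of $\E$ is conservative and Feller. It has a continuous kernel $p_t$ which satisfies, for $0<t\le1$ and with $\xi=(|x-y|^{d_w}/t)^{1/(d_w-1)}$,
\begin{gather*}
c\,t^{-d_f/d_w}e^{-C\xi}\le p_t(x,y)\le C\,t^{-d_f/d_w}e^{-c\xi},\\
|p_t(x,y)-p_t(x',y)|\le C\,t^{-d_f/d_w}\big(|x-x'|/t^{1/d_w}\big)^{2\beta}.
\end{gather*}

\item[(E2)] \cite{GHL03} A function $f\in L^2(\mu)$ belongs to $\F$ if and only if
\[
\sup_{r>0}\ r^{-d_f-d_w}\iint_{|x-y|<r}|f(x)-f(y)|^2\,\mu(dx)\mu(dy)<\infty,
\]
and this supremum is comparable to $\E(f)$. In particular $\operatorname{Var}_\mu f\le C\E(f)$.

\item[(E3)] For $f\in\F_c$, define the energy measure $\Gamma_f$ by $\int g\,d\Gamma_f=\E(f,fg)-\frac12\E(f^2,g)$ for $g\in\F_c$. It has mass $\E(f)$ and no atoms \cite[Theorem 4.3.8]{CF12}, and $\Gamma_f(F\cap\partial Q)=0$ \cite{Hi13}.
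\end{itemize}
By \eqref{selfsim}, $\Gamma_f=\rho^n\sum_{w\in S^n}(\Psi_w)_*\Gamma_{f_w}$. Hence $\Gamma_f$ does not charge the boundary of any $Q_w$, and
\begin{equation}\label{cellmass}
\Gamma_f(F_w)=\rho^n\E(f_w),\qquad w\in S^n.
\end{equation}

The last two facts are standard consequences of the Harnack inequality and heat kernel bounds on the pre-carpet \cite{BB99,BB00,BBK06}. They are needed only in Section \ref{sechom}.
\begin{itemize}
\item[(P1)] Let $a$ be any medium, $x\in P$ and $R>0$. Let $u$ be a bounded weak solution of $\dv(a\nabla u)=g\in L^\infty$ in $P\cap B(x,R)$, with zero conormal derivative on $\partial P$. Then $u$ is continuous and, for $0<\delta<1$,
\[
\osc_{P\cap B(x,\delta R)}u\le C\delta^{\beta}\|u\|_\infty+C\max(R^2,R^{d_w})\|g\|_\infty.
\]
\item[(P2)] For $x\in P$ and $R\ge1$,
\[
\inf_{b\in\R}\int_{P\cap B(x,R)}|u-b|^2\le CR^{d_w}\int_{P\cap B(x,CR)}|\nabla u|^2.
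\]
\end{itemize}

\subsubsection{Oscillations on small cells}
Let $\D=\{T_sg:\ s>0,\ g\in L^2(\mu)\}$. This is a linear subspace of $\F_c$. Every $f\in\F_c$ is the limit of $T_sf\in\D$ as $s\to0$, both uniformly and in energy. Put
\[
\omega_k(f)=\max_{v\in S^k}\ \osc_{F_v}f.
\]

\begin{Lemma}\label{lemosc}
For $f\in\D$, $k\ge0$ and every closed set $K\subset F$,
\[
\limsup_{n\to\infty}\ \rho^n\sum_{w\in S^n,\ F_w\subset K}\omega_k(f_w)^2\le C\ell^{-2\beta k}\,\Gamma_f(K).
\]
\end{Lemma}
\begin{proof}
Let $n$ be large and $t=\ell^{-nd_w}=(\rho m)^{-n}$. Take $w\in S^n$, $v\in S^k$, $z\in F_w$ and $x,x'\in F_{wv}$. We take the geometric mean of the two upper bounds in (E1), and then use the lower bound at a larger time. This gives
\[
|p_t(x,y)-p_t(x',y)|\le C\ell^{-\beta k}p_{Ct}(z,y).
\]
The difference $p_t(x,\cdot)-p_t(x',\cdot)$ has integral zero, so
\[
\omega_k\big((T_tf)_w\big)^2\le C\ell^{-2\beta k}\int p_{Ct}(z,y)|f(y)-f(z)|^2\,\mu(dy).
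\]
Integrate over $z\in F_w$, use $\mu(F_w)=\rho^nt$, and sum over the cells contained in $K$. By the definition of $\Gamma_f$, the measures
\[
\frac1{2t}\Big(\int p_t(z,y)|f(y)-f(z)|^2\,\mu(dy)\Big)\mu(dz)
\]
converge weakly to $\Gamma_f$ as $t\to0$. As $K$ is closed, we obtain the stated bound with $T_tf$ in place of $f$ on the left. Finally $\|f-T_tf\|_\infty\le C_ft$ for $f\in\D$. The corresponding sum for $f-T_tf$ is therefore at most $4C_f^2(\rho m)^nt^2=4C_f^2t$, which tends to $0$.
\end{proof}

\subsection{The two-scale estimate: Theorem \ref{thmcut}}
Label the faces of a cube by $\phi\in\{1\pm,\dots,d\pm\}$. A \emph{flow} of level $n$ assigns an outgoing current $J(w,\phi)$ to each face of each cube $Q_w$, $w\in S^n$, subject to three rules.
\begin{itemize}
\item The currents of each cube sum to zero.
\item The two currents through a face shared by two cubes are opposite.
\item The current vanishes on faces which are neither shared nor contained in $\partial Q$.
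\end{itemize}
Let $t\in\R^{2d}$ with $\sum_\phi t_\phi=0$. The flow has \emph{boundary data} $t$ if, on the face $\phi$ of $Q$, the current equals $t_\phi N^{-n}$ at the end of each full column perpendicular to that face, and vanishes elsewhere. Such flows exist because the face-adjacency graph of the cubes is connected.

Let $q_n(t)$ be the minimum of $\sum_{w,\phi}J(w,\phi)^2$ over these flows. It is a quadratic form on the hyperplane $\sum_\phi t_\phi=0$, invariant under the isometries of $Q$. The reflection $\sigma_j$ changes the sign of $t_{j+}-t_{j-}$ and fixes the other differences and all the sums $t_{i+}+t_{i-}$. Using also the permutations of the coordinates, we find $\alpha_n,\alpha_n'>0$ with
\[
q_n(t)=\alpha_n\sum_j(t_{j+}-t_{j-})^2+\alpha_n'\sum_j(t_{j+}+t_{j-})^2.
\]
We call \emph{straight data} the vector with $t_{1+}=1$, $t_{1-}=-1$ and all other entries zero. Its cost is $4\alpha_n$.

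\paragraph{Turning has bounded cost.} We claim that $\alpha_n'\le3\alpha_n$. Let $J$ be optimal for the straight data. Let $\tau$ exchange $x_1$ and $x_2$, and let $\tau J$ be the image of $J$. Define $J'=J$ on the faces whose center satisfies $x_1<x_2$, $J'=-\tau J$ on those whose center satisfies $x_1>x_2$, and $J'=0$ on the others.

If $\tau Q_w\ne Q_w$, all the faces of $Q_w$ are of the same kind, so its currents sum to zero. If $\tau Q_w=Q_w$, the currents through $1-$ and $2-$ cancel, those through $1+$ and $2+$ cancel, and the others vanish. The other two rules are clear, so $J'$ is a flow. Its boundary data are $t_{1-}=-1$, $t_{2-}=1$ and zero otherwise, and its cost is at most twice that of $J$. Thus $2\alpha_n+2\alpha_n'\le8\alpha_n$, which is the claim. In other words, for every $n$,
\begin{equation}\label{qbound}
q_n\le\alpha_n\,q,\qquad\text{where}\quad q(t)=\sum_j(t_{j+}-t_{j-})^2+3\sum_j(t_{j+}+t_{j-})^2.
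\end{equation}

\paragraph{Adding two scales.} Let $J$ be a flow of level $2$ with straight data. In each cube $Q_w$, $w\in S^2$, place an optimal flow of level $n$ with boundary data $J(w,\cdot)$. The currents match across common faces, because on both sides they are uniformly distributed on the full columns. We obtain a flow of level $n+2$ with straight data. By \eqref{qbound},
\begin{equation}\label{twoscale}
4\alpha_{n+2}\le\alpha_n\,H(J),\qquad H(J)=\sum_{w\in S^2}q\big(J(w,\cdot)\big).
\end{equation}
The functional $H$ does not depend on $n$. The flow $J_0$ which sends the current $N^{-2}$ along each full column in direction $1$ has $H(J_0)=4(\ell/N)^2$.

\paragraph{A strict gain.} All columns here are in direction $1$. Some $s\in S$ lies in a column which is not full. Otherwise membership in $S$ would not depend on the first coordinate, hence by (H1) on any coordinate, and $S$ would not be a proper subset. By (H2) there are therefore two cubes $Q_s$ and $Q_{s'}$ with a common face, such that the column of $Q_s$ is full and that of $Q_{s'}$ is not.

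Their common face contains a $1$-edge. By (H1) and (H4), the grid cubes of level $2$ along this edge belong to $F_2$, both in $Q_s$ and in $Q_{s'}$. We thus find consecutive cubes $w,w'$ in a full column of level $2$, with $w'$ after $w$, whose lateral neighbors $v,v'$ belong to $F_2$ and lie in a column which is not full.

Add to $J_0$ a circulation of size $\varepsilon$ along the loop $w'\to w\to v\to v'\to w'$. The boundary data do not change. In $w$ and in $w'$ the difference $t_{1+}-t_{1-}$ changes from $2N^{-2}$ to $2N^{-2}-\varepsilon$. Every other term of $H$ that changes was zero for $J_0$. So $H$ changes by $-8\varepsilon N^{-2}+O(\varepsilon^2)$. Fixing a small $\varepsilon>0$ in \eqref{twoscale}, we obtain $\gamma\in(0,1)$ such that
\begin{equation}\label{gain}
\alpha_{n+2}\le(\gamma\ell/N)^2\,\alpha_n\qquad\text{for all }n.
\end{equation}

\paragraph{Conclusion.} Take $f\in\F_c$ equal to $0$ near $\{x_1=0\}$ and to $1$ near $\{x_1=1\}$, and let $\bar f_w=\int f_w\,d\mu$. By (E2), the sum of $(\bar f_w-\bar f_{w'})^2$ over face-adjacent pairs of level $n$ is at most $C\rho^{-n}\E(f)$. For large $n$, summation by parts shows that the pairing of these differences with a flow having straight data is $1$. The Cauchy--Schwarz inequality gives $1\le C\alpha_n\rho^{-n}\E(f)$. Comparing with \eqref{gain}, we get $\rho\le\gamma\ell/N$. \qed

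\subsection{Tiled forms: Corollary \ref{corturn} and Theorem \ref{thmuniq}}
\subsubsection{Elementary properties}

\begin{Lemma}\label{lembasic}
Let $D$ be a tiled form.
\begin{itemize}
\item[(i)] The supremum and the infimum of $D_n(f)/\E(f)$ over nonconstant $f\in\F_c$ do not depend on $n$.
\item[(ii)] For $f=(f^1,\dots,f^p)\in\F_c^p$ and $\Phi\in C^1(\R^p)$,
\[
D_n(\Phi(f))^{1/2}\le\sum_i\|\partial_i\Phi(f)\|_\infty\,D_n(f^i)^{1/2}.
\]
\end{itemize}
\end{Lemma}
\begin{proof}
(i) A bound on $D_{n+1}/\E$ passes to $D_n/\E$ by summation over cells. For the converse, let $\varphi:F\to F$ be the folding map, equal to $\sigma_1^{s_1}\cdots\sigma_d^{s_d}\circ\Psi_s^{-1}$ on $F_s$. It is continuous, and
\[
D_n(f\circ\varphi)=\rho m\,D_{n+1}(f),\qquad \E(f\circ\varphi)=\rho m\,\E(f).
\]

(ii) For $w\in S^k$ let $b_w=\nabla\Phi(f_w(0))$, and write $\Phi(f_w)=b_w\cdot f_w+g^w$. The remainder $g^w$ is a Lipschitz function of $f_w$, with a constant $\varepsilon_k$ that tends to $0$ uniformly in $w$. Since $\E$ is a Dirichlet form, $\E(g^w)\le\varepsilon_k^2\sum_i\E(f^i_w)$. Decomposing $D_n$ over the cells of level $k$ and using Minkowski's inequality, we get
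\[
D_n(\Phi(f))^{1/2}\le\sum_i\max_w|b_w^i|\,D_n(f^i)^{1/2}+\varepsilon_k\Big(\|D\|\sum_i\E(f^i)\Big)^{1/2}.
\]
Let $k\to\infty$.
\end{proof}

Call $\theta\in\Theta_j$ \emph{symmetric} if $\theta\circ\sigma_j=1-\theta$ and $\theta\circ\sigma_i=\theta$ for $i\ne j$. By averaging over reflections, the infimum defining $\kappa_j(D_n)$ may be restricted to symmetric functions.

\subsubsection{Conductances and increments along edges}
For $f\in C(F)$ define
\[
e^n_j(f)=\rho^n\sum_{w\in S^n}\sum_{[p,q]}|f_w(p)-f_w(q)|^2,
\]
where $[p,q]$ runs over the $j$-edges of $Q$. Lemma \ref{lemosc} with $k=0$ gives
\begin{equation}\label{eupper}
\limsup_ne^n_j(f)\le C\E(f),\qquad f\in\D.
\end{equation}

\begin{Lemma}\label{leminterp}
For $f\in\D$ we have $\E(f)\le C\liminf_n\sum_je^n_j(f)$. If $D$ is a tiled form and $D_0\ge\delta\E$ for some $\delta>0$, then
\[
\|D\|\le C\liminf_{n\to\infty}\max_j\kappa_j(D_n),
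\]
where $C$ does not depend on $\delta$.
\end{Lemma}
\begin{proof}
Choose symmetric $\theta_j\in\Theta_j$ with $D_n(\theta_j)\le\kappa_j(D_n)+1/n$. The map $\vartheta=(\theta_1,\dots,\theta_d):F\to Q$ commutes with the reflections $\sigma_j$, and sends the points of each face of $Q$ into that face.

Let $f\in\D$. For $w\in S^n$, let $M_w$ be the multilinear function on $Q$ which agrees with $f_w$ at the vertices. Define $g^n$ by $(g^n)_w=M_w\circ\vartheta$. By the two properties of $\vartheta$, these definitions agree wherever two cells meet. Hence $g^n\in\F_c$, and $\|g^n-f\|_\infty\le\omega_n(f)\to0$. On $Q$, the derivative $\partial_jM_w$ is bounded by the largest increment of $f_w$ along a $j$-edge. Lemma \ref{lembasic}(ii) then gives
\[
D_0(g^n)\le C\sum_j\big(\kappa_j(D_n)+1/n\big)\,e^n_j(f).
\]
The right side is bounded by \eqref{eupper}. Since $D_0\ge\delta\E$, the sequence $g^n$ is bounded in $\F$, and so it converges weakly to $f$ in $\F$. The form $D_0$ extends to a bounded nonnegative form on $\F$, which is weakly lower semicontinuous. Therefore
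\[
D_0(f)\le C\liminf_n\sum_j\kappa_j(D_n)\,e^n_j(f).
\]
The case $D=\E$ is the first assertion. The second follows from \eqref{eupper}, the density of $\D$ and Lemma \ref{lembasic}(i).
\end{proof}

Conversely, conduction in direction $j$ controls the increments along $j$-edges.

\begin{Lemma}\label{lemcolumn}
For every tiled form $D$, all $n,k\ge0$ and all $f\in\F_c$,
\begin{gather}
\kappa_j(D_{n+k})\le4(\ell/\rho)^k\,\kappa_j(D_n),\label{coarsen}\\
e^n_j(f)\le\frac{C(\ell/\rho)^k}{\kappa_j(D_{n+k})}\,D_0(f)+C\rho^n\sum_{w\in S^n}\omega_k(f_w)^2.\label{edgebound}
\end{gather}
In \eqref{edgebound} we assume that $\kappa_j(D_{n+k})>0$.
\end{Lemma}
\begin{proof}
Let $[p,q]$ be a $j$-edge of $Q$, with $p_j=0$, and let $L=\ell^k$. The column of level $k$ along this edge is full. Call its cells $w^0,\dots,w^{L-1}$, in increasing order of $x_j$. Suppose that $f\le b$ on the first end face of the column and $f\ge b'>b$ on the last. Set
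\[
g=\sum_{i=0}^{L-1}(-1)^if_{w^i}\circ\sigma_j^{\,i}.
\]
Let $f^{(0)},\dots,f^{(L)}$ be the restrictions of $f$ to the successive cross-sections of the column, viewed as functions on one face of $F$. On the faces $\{x_j=0\}$ and $\{x_j=1\}$ the sum defining $g$ telescopes. If $L$ is odd, $g$ equals $f^{(0)}$ on the first face and $f^{(L)}$ on the second. If $L$ is even, it equals $f^{(0)}-f^{(L)}$ on the first and $0$ on the second.

In both cases the minimum of $g$ on the second face exceeds its maximum on the first by at least $b'-b$. Composing $g$ with a $C^1$ function of slope at most $2/(b'-b)$ produces an element of $\Theta_j$. By Lemma \ref{lembasic}(ii) and reflection invariance,
\begin{equation}\label{colineq}
\kappa_j(D_{n+k})(b'-b)^2\le4D_{n+k}(g)\le4L\sum_iD_{n+k}(f_{w^i})\le4(\ell/\rho)^kD_n(f).
\end{equation}
Taking $f\in\Theta_j$, $b=0$ and $b'=1$ gives \eqref{coarsen}. For general $f$, apply \eqref{colineq} to $f$ or $-f$ to get
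\[
\kappa_j(D_{n+k})\big(|f(p)-f(q)|-2\omega_k(f)\big)_+^2\le4(\ell/\rho)^kD_n(f).
\]
Apply this to each $f_w$, $w\in S^n$, multiply by $\rho^n$ and sum. This gives \eqref{edgebound}.
\end{proof}

\subsubsection{Conduction in two directions}
\begin{proof}[Proof of Corollary \ref{corturn}]
We may take $i=1$ and $\|D\|=1$. The idea is that small lateral conductances allow us to choose the potential independently in each column. Fix $\theta\in\Theta_1$ once and for all, and let $k,h\ge1$.

We first define functions $u^w$ on $F$ for $w\in S^k$. If $w$ is cube number $t\in\{0,\dots,\ell^k-1\}$ of a full column in direction $1$, let $u^w=(t+\theta)/\ell^k$. In a column which is not full, select a missing cube, and let $u^w=0$ for the cubes before it and $u^w=1$ for the cubes after it. Within each column these functions match across common faces. They equal $0$ on the face $\{x_1=0\}$ of $Q$ and $1$ on the opposite face. Moreover
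\begin{equation}\label{straightcost}
\rho^k\sum_{w\in S^k}\E(u^w)=(\rho N/\ell)^k\,\E(\theta).
\end{equation}

Next we construct a lateral cutoff. For $j\ge2$ take a symmetric $\theta_j\in\Theta_j$. For $v\in S^h$, let $(\chi_j)_v$ be $\theta_j$ if $Q_v$ touches $\{x_j=0\}$, be $1-\theta_j$ if $Q_v$ touches $\{x_j=1\}$, and be $1$ otherwise. By the symmetry of $\theta_j$, this defines a function $\chi_j\in\F_c$, invariant under $\sigma_1$. The product $\chi=\prod_{j\ge2}\chi_j$ vanishes on the lateral faces of $Q$. It equals $1$ on the cells of level $h$ which do not touch $\partial Q$.

Now define $g$ by
\[
g_w=\chi\,u^w+(1-\chi)\,\theta_w,\qquad w\in S^k.
\]
On the lateral faces of the cubes $Q_w$ we have $g=\theta$. Across the other faces the three functions involved match. So $g$ is continuous, and $g\in\Theta_1$. Apply Lemma \ref{lembasic}(ii) in each cell $F_{wv}$, $v\in S^h$, noting that $g_{wv}=(u^w)_v$ if $Q_v$ does not touch $\partial Q$. With \eqref{straightcost} and \eqref{cellmass} we get
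\[
D_n(g)\le C(\rho N/\ell)^k\E(\theta)+C\,\Gamma_\theta(K_{k,h})+C(\rho m)^{k+h}\sum_{j\ge2}D_{n+k+h}(\theta_j),
\]
where
\begin{equation}\label{layer}
K_{k,h}=\bigcup\big\{F_{wv}:\ w\in S^k,\ v\in S^h,\ Q_v\cap\partial Q\ne\emptyset\big\}.
\end{equation}
By Theorem \ref{thmcut} we can fix $k$ so that the first term is at most $\eta/2$. As $h\to\infty$, the set $K_{k,h}$ decreases to a subset of the boundaries of the cubes of level $k$, which is null for $\Gamma_\theta$. So we can fix $h$ so that the second term is at most $\eta/2$. It remains to take the infimum over the $\theta_j$ and to use \eqref{coarsen}.
\end{proof}

\begin{Lemma}\label{lemtwo}
There is $c_1>0$, depending only on the carpet, with the following property. Let $D$ be a tiled form with $\|D\|=1$ and $D_0\ge\delta\E$ for some $\delta>0$. Then for every large $n$, at least two indices $j$ satisfy $\kappa_j(D_n)\ge c_1$.
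\end{Lemma}
\begin{proof}
By Lemma \ref{leminterp} there is $c_0>0$, depending only on the carpet, such that for every large $n$ some index $i$ has $\kappa_i(D_n)\ge c_0$. Corollary \ref{corturn} with $\eta=c_0/2$ supplies a second index.
\end{proof}

\subsubsection{One direction controls the whole energy}
When $d\ge3$, Lemma \ref{lemtwo} does not give conduction in every direction. We get around this by applying it to a limit of the sums $e^n_1$, which is symmetric in the other $d-1$ directions. Fix a nonprincipal ultrafilter $\U$ on $\N$.

\begin{Lemma}\label{lemG}
There are tiled forms $G^1,\dots,G^d$ such that
\[
G^j_0(f)=\lim_{n\to\U}e^n_j(f)\qquad\text{for }f\in\D.
\]
A permutation of the coordinates permutes these forms in the same way.
\end{Lemma}
\begin{proof}
Point evaluations need not be bounded on $\F$, so we first regularize them. Define $e_j^{n,k}(f)$ like $e_j^n(f)$, but replace each value $f_w(p)$ by the average of $f_w$ over the cell of level $k$ containing the vertex $p$. By (E2) and \eqref{selfsim}, $e_j^{n,k}\le C_k\E$ for all $n$. These forms are invariant under the reflections, and $e_j^{n,k}(f)=\rho\sum_se_j^{n-1,k}(f_s)$. Therefore
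\[
G^{j,k}_i(f)=\lim_{n\to\U}e_j^{n-i,k}(f),\qquad i\ge0,
\]
defines a tiled form. For $f\in\D$, Lemma \ref{lemosc} gives
\[
\limsup_n\big|e_j^{n,k}(f)^{1/2}-e_j^n(f)^{1/2}\big|\le C\ell^{-\beta k}\E(f)^{1/2}.
\]
Together with \eqref{eupper}, this shows that $G^{j,k}_i\le C\E$ on $\D$, with $C$ independent of $k$ and $i$. The same bound holds on $\F_c$ by density. It also shows that $G^{j,k}_i(f)\to\lim_{n\to\U}e_j^{n-i}(f)$ as $k\to\infty$, for $f\in\D$. By the uniform bound, $G^{j,k}_i$ converges pointwise on all of $\F_c$. The limits $G^j_i$ inherit the properties of a tiled form and the covariance under permutations.
\end{proof}

Let $D$ be a tiled form, and suppose that $\kappa_j(D_{n+k})\ge c_1$ for all $n$ in some set belonging to $\U$. Taking the limit along $\U$ in \eqref{edgebound} and using Lemma \ref{lemosc}, we obtain
\begin{equation}\label{GleD}
G^j_0\le C_kD_0+C\ell^{-2\beta k}\E.
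\end{equation}
This holds first on $\D$, and then on $\F_c$ by density.

\begin{Lemma}\label{lemkorn}
There is $c_2>0$ such that $G_0^j\ge c_2\E$ for every $j$.
\end{Lemma}
\begin{proof}
By Lemma \ref{leminterp}, $\sum_jG_0^j\ge c\E$. The norms $\|G^j\|$ are equal, so $\|G^1\|\ge c/d$. For $\delta>0$, apply Lemma \ref{lemtwo} to
\[
D=\frac{G^1+\delta\E}{\|G^1\|+\delta}.
\]
For every large $n$, some $j\ge2$ has $\kappa_j(D_n)\ge c_1$. The form $D_n$ is invariant under permutations of $x_2,\dots,x_d$, so this holds for all $j\ge2$. Hence \eqref{GleD} holds for all $j\ge2$ and all $k$. Summing over $j$ and letting $\delta\to0$, we find
\[
c\,\E\le\sum_jG^j_0\le C_kG^1_0+C\ell^{-2\beta k}\E.
\]
Choose $k$ so large that the last term is at most $c\E/2$. This proves the lemma for $j=1$, and the other cases follow by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmuniq}]
First let $D$ be as in Lemma \ref{lemtwo}. Fix $k$ so that the coefficient of $\E$ in \eqref{GleD} is at most $c_2/2$. Since $\U$ is an ultrafilter, there is an index $j$ for which the set $\{n:\kappa_j(D_{n+k})\ge c_1\}$ belongs to $\U$. Then \eqref{GleD} and Lemma \ref{lemkorn} give
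\begin{equation}\label{unifcoer}
D_0\ge c_3\E,
\end{equation}
where $c_3>0$ depends neither on $D$ nor on $\delta$.

Now let $D$ be any tiled form, and let $\lambda=\inf D_0/\E$. By Lemma \ref{lembasic}(i), $D'=D-\lambda\E$ is a tiled form, and $\inf D'_0/\E=0$. Applying \eqref{unifcoer} to $(D'+\delta\E)/(\|D'\|+\delta)$ gives $\delta\ge c_3(\|D'\|+\delta)$ for every $\delta>0$. Hence $\|D'\|=0$.
\end{proof}

\subsection{Homogenization: Theorems \ref{thmres} and \ref{thmdiff}}\label{sechom}
\subsubsection{Limits of the energies}
For a medium $a$ and $u\in C(Q)$, let
\[
A^n(u)=(\rho\ell^{d-2})^n\int_{F_n}\nabla u\cdot a(\ell^nx)\nabla u\,dx
\]
if $u$ is in $H^1$ on each cube of $F_n$, and let $A^n(u)=\infty$ otherwise. For $w\in S^k$ with $k\le n$, let $A^{n,w}$ be the functional $A^{n-k}$ for the medium $a(\cdot+\ell^n\Psi_w(0))$. This is a translate of $a$ by a vector of $\Z^d$. A change of variables gives
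\begin{equation}\label{Asplit}
A^n(u)=\rho^k\sum_{w\in S^k}A^{n,w}(u_w).
\end{equation}

We use $\Gamma$-convergence for the \emph{uniform} topology of $C(Q)$. Thus $A^n$ $\Gamma$-converges to $A$ if $\liminf A^n(u_n)\ge A(u)$ whenever $u_n\to u$ uniformly, and if every $u$ has a \emph{recovery sequence} $u_n\to u$ with $A^n(u_n)\to A(u)$. Since $C(Q)$ is separable, every sequence has a $\Gamma$-convergent subsequence. A $\Gamma$-limit is lower semicontinuous, and a $\Gamma$-limit of nonnegative quadratic forms is a quadratic form \cite{DM93}.

By Tietze's theorem, it is enough to define $u_n$ on $F_n$ and to check that $\sup_{F_n}|u_n-u|\to0$. It follows that $A(u)$ depends only on the restriction of $u$ to $F$. We regard $A$ as a functional on $C(F)$, and extend functions from $F$ to $Q$ without comment. We set $\E=\infty$ on $C(F)\setminus\F_c$.

In the next two lemmas, $n$ runs through a subsequence and the medium is deterministic. It is arbitrary and may depend on $n$.

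\begin{Lemma}\label{lemgamma}
Suppose that $A^{n,w}$ $\Gamma$-converges to $A^w$ for every word $w$, including the empty word. Then
\[
c\,\E\le A^w\le C\E\ \text{ on }C(F),\qquad A^w(f)=\rho\sum_{s\in S}A^{ws}(f_s)\ \text{ for }f\in\F_c.
\]
\end{Lemma}
\begin{proof}
The media being arbitrary, it suffices to treat the empty word. Write $A$ for the corresponding limit.

\emph{Lower bound.} Let $\mu_n$ be the normalized Lebesgue measure on $F_n$, which converges weakly to $\mu$. Extend $u(\ell^{-n}\cdot)$ from $P_n$ to $P$ by repeated reflection. Sum (P2) over a covering of $P_n$ by balls of radius $2r\ell^n$ with bounded overlap. For $\ell^{-n}\le r\le 2\sqrt d$ this gives
\[
\iint_{|x-y|<r}|u(x)-u(y)|^2\,\mu_n(dx)\mu_n(dy)\le Cr^{d_f+d_w}A^n(u).
\]
Pass to the limit along a recovery sequence and use (E2). We get $\E\le CA$.

\emph{Upper bound.} For $f\in\D$, let $v_n$ be the function on $F_n$ which is multilinear on each cube of level $n$ and agrees with $f$ at the vertices. It is continuous and converges uniformly to $f$. The contribution of $Q_w$ to $A^n(v_n)$ is at most $C\rho^n\omega_0(f_w)^2$. By Lemma \ref{lemosc}, $A(f)\le C\E(f)$. The bound extends to $\F_c$ by lower semicontinuity, since $T_sf\to f$ uniformly and in energy.

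\emph{Additivity.} The inequality $A(f)\ge\rho\sum_sA^s(f_s)$ follows from \eqref{Asplit}. Both sides are quadratic forms bounded by $C\E$, so it is enough to prove the reverse inequality for $f\in\D$. Let $v_n$ be as above, and let $u_n^s$ be a recovery sequence for $A^s(f_s)$.

Fix $h\ge1$. By regularity of $\E$, there is $\zeta\in\F_c$ equal to $-1$ on $F\cap\partial Q$ and to $2$ on the cells of level $h$ which do not touch $\partial Q$. Take a recovery sequence for $\zeta$ and truncate it to $[0,1]$. For large $n$ we get functions $\zeta_n$ on $F_{n-1}$ which vanish on $\partial Q$ and equal $1$ in the cubes of level $h$ not touching $\partial Q$. By ellipticity, $A^{n,s}(\zeta_n)$ is bounded for every $s$. Define
\[
(u_n)_s=\zeta_nu_n^s+(1-\zeta_n)(v_n)_s.
\]
Then $u_n$ is continuous on $F_n$ and converges uniformly to $f$. The gradient of $(u_n)_s$ is
\[
\zeta_n\nabla u_n^s+(1-\zeta_n)\nabla(v_n)_s+\big(u_n^s-(v_n)_s\big)\nabla\zeta_n.
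\]
The energy of the last term tends to zero. We bound that of the first two by convexity, and apply Lemma \ref{lemosc} to the set $K_{1,h}$ of \eqref{layer}. This gives
\[
A(f)\le\liminf_nA^n(u_n)\le\rho\sum_sA^s(f_s)+C\,\Gamma_f(K_{1,h}).
\]
The last term tends to $0$ as $h\to\infty$, because $\Gamma_f$ does not charge the boundaries of the cubes $Q_s$.
\end{proof}

\begin{Lemma}\label{lemconv}
In the situation of Lemma \ref{lemgamma}, let $A$ be the limit of $A^n$.
\begin{itemize}
\item[(i)] For every $j$, $\rho^n/R^n_j\to\kappa_j(A)$.
\item[(ii)] Suppose that $A=\lambda\E$, and let $\tau_n$ be numbers with $\tau_n(\rho m)^{-n}\to1/\lambda$. If $x_n\in F$ and $x_n\to x$, then the process $\ell^{-n}Y^n(\tau_n\,\cdot)$ started from $x_n$ converges in law to $B$ started from $x$.
\end{itemize}
\end{Lemma}
\begin{proof}
(i) We take $j=1$. The number $\rho^n/R^n_1$ is the minimal rescaled energy among functions with boundary values $0$ and $1$. Let $\theta\in\Theta_1$, with recovery sequence $u_n$, and let $\varepsilon>0$ be small. For large $n$, the truncation of $(u_n-\varepsilon)/(1-2\varepsilon)$ to $[0,1]$ has these boundary values. Hence $\limsup\rho^n/R_1^n\le\kappa_1(A)$.

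For the converse it suffices to show that the minimizers, which take values in $[0,1]$, are equicontinuous after rescaling to $F_n$. Indeed any uniform limit has finite energy and the right boundary values, and so belongs to $\Theta_1$.

Let $u$ be the minimizer on $P_n$ and let $x\in P_n$. After reflecting the medium, and replacing $u$ by $1-u$ if necessary, we may assume that $x\in[0,\ell^n/2]^d$. Translate the problem by $z=(\ell^n,0,\dots,0)$. By (H4) the block $P_n+z$ is contained in $P$. Reflect across the hyperplane $\{x_1=\ell^n\}$, extending $u$ oddly and $a$ by symmetry. The set $P\cap B(x+z,\ell^n/2)$ is contained in the two blocks $P_n$ and $P_n+z$, and the extended function is a weak solution there, bounded by $1$. So (P1) gives a H\"older bound which is uniform in $n$ after rescaling.

(ii) The rescaled process $Z^n$ has Dirichlet form $\tau_n(\rho m)^{-n}A^n$ on $L^2(F_n,\mu_n)$. For $g\in C(Q)$, let $u_n$ be the image of $g$ under its resolvent at $1$. Then $\|u_n\|_\infty\le\|g\|_\infty$, and $u_n$ minimizes
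\[
\tau_n(\rho m)^{-n}A^n(u)+\int(u^2-2gu)\,d\mu_n.
\]
In the variables of $P_n$ it solves $\dv(a\nabla u_n)=\tau_n^{-1}(u_n-g)$. As before, we may reflect the medium so that a given point lies in $[0,\ell^n/2]^d$. Then (P1) applies directly in balls of radius $r\ell^n$ with $r\le1/2$. It bounds the oscillation of $u_n$ at distance $\delta r$ in $F_n$ by $C(\delta^\beta+r^2)\|g\|_\infty$. So the $u_n$ are equicontinuous.

By $\Gamma$-convergence, any uniform limit minimizes $\E(u)+\int(u^2-2gu)\,d\mu$ over $\F_c$, and hence over $\F$. Thus $u_n$ converges uniformly to the image $u$ of $g$ under the resolvent of $B$. These functions $u$ make up the domain of the Feller generator of $B$, which is dense in $C(F)$. The processes
\[
u_n(Z^n_t)-\int_0^t(u_n-g)(Z^n_s)\,ds
\]
are martingales, and $u_n-g$ is uniformly bounded. By \cite[Theorems 3.9.1 and 3.9.4]{EK86}, the laws of $Z^n$ are tight. Every limit takes values in $F$ and solves the martingale problem for the generator of $B$, so it is the law of $B$ \cite[Theorem 4.4.1]{EK86}. All paths are continuous, so the convergence holds for the locally uniform topology.
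\end{proof}

\subsubsection{Identification of the limit}
\begin{proof}[Proof of Theorems \ref{thmres} and \ref{thmdiff}]
Apply Lemmas \ref{lemgamma} and \ref{lemconv}(i) to subsequences, with $a=I$. They show that $R_j^n/\rho^n$ is bounded above and below in that case. By ellipticity, $c\rho^n\le R^n_j\le C\rho^n$ for every medium. This gives the bounds on $r_n$.

For the two convergence statements, it is enough to show that every subsequence has a further subsequence along which they hold. Choose a countable base $\mathcal O$ of the topology of $C(Q)$, invariant under the reflections $\sigma_j$. Consider the random variables
\[
\xi^n_{w,O}=\inf_{u\in O}A^{n,w}(u)\in[0,\infty],\qquad w\text{ a word},\quad O\in\mathcal O.
\]
They are measurable, since each infimum can be taken over a fixed countable set. The arrays $\xi^n$ take values in a compact metrizable space, so they converge in law along a further subsequence.

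Our two statements depend, for each $n$, only on the law of the medium. By Skorokhod's representation theorem, we may therefore replace $a$ at step $n$ by a copy $a_n$, in such a way that $\xi^n\to\xi$ almost surely. Then, almost surely, each $A^{n,w}$ $\Gamma$-converges to
\[
A^w(u)=\sup\{\xi_{w,O}:\ u\in O\in\mathcal O\}.
\]
The hypotheses on the medium pass to the limit as follows.
\begin{itemize}
\item By (A1), the law of $A^w(f)$ depends on $w$ only through its length.
\item By (A3), $A^w(f\circ\sigma_j)$ and $A^w(f)$ have the same law.
\item By (A2), $A^w$ and $A^{w'}$ are independent if $Q_w\cap Q_{w'}=\emptyset$.
\end{itemize}
The first two properties and Lemma \ref{lemgamma} show that
\[
D_k(f)=\EE[A^w(f)],\qquad w\in S^k,
\]
defines a tiled form with $D_0\ge c\E$. By Theorem \ref{thmuniq}, $D_0=\lambda\E$ for some $\lambda>0$.

It remains to see that the limit $A$ for the empty word is not random. For $f\in\F_c$ and every $k$,
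\[
A(f)=\sum_{w\in S^k}\rho^kA^w(f_w).
\]
By \eqref{cellmass}, the term indexed by $w$ lies between $0$ and $C\Gamma_f(F_w)$. It is uncorrelated with all but at most $3^d$ of the terms. Hence
\[
\operatorname{Var}A(f)\le C\sum_{w\in S^k}\Gamma_f(F_w)^2\le C\,\E(f)\max_{w\in S^k}\Gamma_f(F_w).
\]
The right side tends to $0$ as $k\to\infty$, because $\Gamma_f$ has no atoms. So $A(f)=\lambda\E(f)$ almost surely. Apply this to a countable subset of $\F_c$ which is dense in energy, and use $c\E\le A\le C\E$. We find that $A=\lambda\E$ almost surely.

By Lemma \ref{lemconv}(i), $\rho^n/R^n_j\to\lambda$ almost surely for every $j$. By bounded convergence, $r_n/\rho^n\to1/\lambda$. Thus $R^n_j/r_n\to1$, which proves Theorem \ref{thmres}. Lemma \ref{lemconv}(ii) now applies with $\tau_n=m^nr_n$. Almost surely it gives convergence in law for every convergent sequence of starting points in $F$. Since $F$ is compact and $B$ is Feller, the convergence is uniform in the starting point. This proves Theorem \ref{thmdiff}.
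\end{proof}

Corollary \ref{coriso} is the case of Theorem \ref{thmres} in which $a$ is a deterministic constant diagonal matrix.

\end{document}
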